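\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Rp}{\mathbb{R}_{\geq 0}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fin}{^{\mathrm{in}}}
\newcommand{\fout}{^{\mathrm{out}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Complete Subdivisions in Regular Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  By a theorem of Bollob\'as and Thomason and of Koml\'os and
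  Szemer\'edi, degree $O(k^2)$ forces a subdivision of the complete
  graph on $k$ vertices. In digraphs, no bound on the minimum in- and
  out-degree forces even the complete digraph on three vertices. The
  known counterexamples are very irregular, and for regular digraphs
  Steiner recently obtained subdivisions of bidirected stars and of
  cylindrical walls.

  We prove that regular digraphs of large degree contain subdivisions
  of all digraphs. Degree $O(k^2)$ forces a subdivision of the complete
  digraph on $k$ vertices, which is optimal up to the constant. More
  generally, degree $O(m)$ forces every digraph with at most $m$
  vertices and $m$ edges, and the same holds in Eulerian digraphs whose
  degrees are within a constant factor of each other. The proof follows
  the plan of the directed grid theorem of Kawarabayashi and Kreutzer:
  we build a structure which routes paths in one direction and then
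  close it up with a linkage from its bottom to its top.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Mader \cite{Mader67} says that every graph of
sufficiently large minimum degree contains a subdivision of the
complete graph on $k$ vertices. Bollob\'as and Thomason \cite{BT98} and
Koml\'os and Szemer\'edi \cite{KS96} showed that the degree needed is
of order $k^2$.

The corresponding statement for digraphs is false. Constructions of
Thomassen \cite{Thomassen85} and Mader \cite{Mader85} give digraphs of
arbitrarily large minimum in- and out-degree with no subdivision of the
complete digraph on three vertices. There are two ways to respond. One
can ask for less, as in Mader's conjecture \cite{Mader85} that large
minimum out-degree forces a subdivision of every acyclic digraph; see
\cite{Aboulker19,GSS22} for work in this direction. Or one can assume
more about the host. Subdivisions of large complete digraphs are known
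to exist in tournaments of large minimum out-degree \cite{GPS21} and in
digraphs whose minimum out-degree is large compared with their number
of vertices \cite{KOY08}. Aboulker et al.\ \cite{Aboulker19} asked
whether large strong connectivity is enough. If the paths only have to
be edge disjoint, then large minimum degree is enough in Eulerian
digraphs \cite{DMMS12,GL24}.

The simplest degree condition which excludes the counterexamples is
regularity. A digraph is \emph{$d$-regular} if all its in- and
out-degrees are equal to $d$.

\begin{problem}\label{prob:main}
  Is there a function $f\colon\N\to\N$ such that every regular digraph
  of degree at least $f(k)$ contains a subdivision of the complete
  digraph on $k$ vertices?
\end{problem}

Even special cases of this problem have been difficult. Following a
question of Seymour, Mader \cite{Mader10} conjectured that a regular
digraph of large degree has many cycles which share one vertex and are
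otherwise disjoint. This asks for a subdivision of a bidirected star.
It was proved only in 2026, by Steiner \cite{Steiner26}. Steiner also
showed that $d$-regular digraphs have directed tree-width $\Omega(d)$.
By the directed grid theorem \cite{KK15} they therefore contain
subdivisions of large cylindrical walls, and hence of many planar
digraphs of maximum total degree three. He suggested looking for wider
classes of subdivisions in regular digraphs. To our knowledge these are
the strongest previous results on Problem~\ref{prob:main}. They cover
neither the complete digraph on three vertices nor any non-planar
digraph.

The usual undirected argument passes to a highly connected subgraph and
then links prescribed pairs of vertices in it. Both steps fail here.
There are regular digraphs of every degree without a strongly
$2$-edge-connected subdigraph \cite{Mader10}, and there are digraphs of
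arbitrarily large strong connectivity which are not $2$-linked
\cite{Thomassen91}.

Our main result solves Problem~\ref{prob:main}, with the same order of
magnitude as in undirected graphs.

\begin{theorem}\label{thm:main}
  There is a constant $C$ such that, for every $k\geq 1$, every regular
  digraph of degree at least $Ck^2$ contains a subdivision of the
  complete digraph on $k$ vertices.
\end{theorem}

Degree $k^2/4$ is necessary (see Example~\ref{ex:lower}). We prove the
theorem in the following more general form. A digraph is
\emph{Eulerian} if at each vertex the in-degree equals the out-degree.

\begin{theorem}\label{thm:general}
  Let $m,\kappa,d$ be positive integers with $d\geq 10^{47}\kappa^5m$.
  Let $G$ be an Eulerian digraph in which all out-degrees are between
  $d$ and $\kappa d$. Then $G$ contains a subdivision of every digraph
  with at most $m$ vertices and at most $m$ edges.
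\end{theorem}

Theorem~\ref{thm:main} is the case $\kappa=1$, $m=k^2$. We have not
tried to optimise the constant or the exponent of $\kappa$.

For regular digraphs, Theorem~\ref{thm:general} answers the question of
Aboulker et al.\ positively, and no connectivity is needed. It contains
Steiner's linear bound for stars, with a much worse constant. It also
shows that degree $O(k^2)$ forces a cylindrical wall of order $k$, and
that every $d$-regular digraph has two vertices joined by $\Omega(d)$
paths in each direction, all internally disjoint.

\medskip
\noindent\textbf{Organisation and overview of the proof. }
Section~\ref{sec:prelims} fixes notation and recalls three standard
tools. In Section~\ref{sec:linked} we restate our result in terms of
linked sets. Sections~\ref{sec:core} to~\ref{sec:closing} contain the
proof.

The plan of the proof is taken from Kawarabayashi and Kreutzer
\cite{KK15}, who build on Reed, Robertson, Seymour and Thomas
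\cite{RRST96}. They first construct a \emph{fence}, which routes paths
from its top to its bottom, and they keep the top and the bottom inside
a well-linked set. This gives a \emph{bottom-up linkage}, which closes
the fence into a cylinder. The difficulty is that the linkage may run
through the fence, and they control this by choosing it minimal. We
also use the idea, from Section~4 of \cite{KK15}, that families of
paths which intersect sparsely contain disjoint representatives and so
yield a clique.

Each ingredient is replaced by a weighted one. In
Section~\ref{sec:core} we find a \emph{core}, which takes the place of
the well-linked set. Few edges leave a core, but it cannot be split by
a small cut. In Section~\ref{sec:fence} we use a random walk in the
core to construct a \emph{spread fence}, whose connections are random
paths that are unlikely to meet each other. This is the main new step.
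In Section~\ref{sec:closing} we weight each vertex by the probability
that the fence uses it and show that there is a bottom-up linkage of
small weight. Most of the fence survives the deletion of this linkage,
and together they contain the subdivision.

Several other ideas have earlier sources. The choice of the core is a
variant of the expander extraction in \cite{KS96}. Steiner
\cite{Steiner26} uses a similar minimal choice, and also uses the
Eulerian property of the whole digraph to turn undirected connectivity
of a part into directed connectivity. The passage from an isoperimetric
inequality to a flow of small energy is familiar from the study of
transient graphs \cite{Thomassen92}. Our bound on the Green function of
the walk is modelled on the bubble condition for self-avoiding walks
\cite{MS93}. Random walks were used to find undirected subdivisions in
\cite{JLMY21}, and the local lemma was used to select disjoint paths in
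\cite{RW12}.

\section{Preliminaries}\label{sec:prelims}

For $n\in\N$ we write $[n]:=\{1,\dots,n\}$. The indicator function of a
set $X$ is $\one_X$.

\subsection{Background from graph theory}

Digraphs are finite and non-empty and have no loops or parallel edges.
Two vertices may be joined by an edge in each direction, and in the
\emph{complete digraph} any two vertices are. Paths, walks and cycles
are directed. The \emph{interior} of a path is the set of its vertices
other than its ends. A \emph{subdivision} of a digraph $F$ is obtained
by replacing each edge $(x,y)$ by an $x$-$y$ path, so that the
interiors of these paths are pairwise disjoint and avoid $V(F)$. A
\emph{$B$-$A$ linkage of order $r$} is a set $\RRR$ of $r$ pairwise
vertex disjoint paths, each starting in $B$ and ending in $A$. We write
$V(\RRR)$ for the set of their vertices.

\begin{example}\label{ex:lower}
  Replace each edge of $K_{d,d}$ by two opposite edges. The result is
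  $d$-regular. Suppose it contains a subdivision of the complete
  digraph on $k$ vertices, with $a$ of these on one side. Each edge
  between two of them on the same side must be subdivided. Hence
  \[
    2d\geq k+a(a-1)+(k-a)(k-a-1)=a^2+(k-a)^2\geq k^2/2 .
  \]
\end{example}

\begin{definition}[balanced digraph]
  Let $d,\kappa$ be positive integers. A digraph $G$ is
  \emph{$(d,\kappa)$-balanced} if each vertex $v$ has the same in- and
  out-degree $\deg(v)$, and $d\leq\deg(v)\leq\kappa d$.
\end{definition}

For $X\subseteq V(G)$ let $\partial(X)$ be the number of edges leaving
$X$. In a balanced digraph this is also the number of edges entering
$X$.

\begin{notation}
  For a non-negative function $f$ on vertices we write
  \[
    f(X):=\sum_{v\in X}f(v)\qquad\text{and}\qquad
    \norm{f}:=\Big(\sum_v f(v)^{3/2}\Big)^{2/3}.
  \]
  Thus $\norm{\cdot}$ always denotes the $\ell^{3/2}$-norm. Functions
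  defined on a subset of $V(G)$ are extended by zero. H\"older's
  inequality gives $\sum_vf(v)w(v)\leq\norm f\,(\sum_vw(v)^3)^{1/3}$
  for $w\geq0$, and in particular
  \begin{equation}\label{eq:holder}
    f(X)\leq\norm f\,|X|^{1/3}.
  \end{equation}
\end{notation}

\subsection{Flows and random paths}

A \emph{flow} in $G$ is any function $\varphi\colon E(G)\to\Rp$. We
write $\varphi\fin(v)$ and $\varphi\fout(v)$ for its sum over the edges
entering and leaving $v$, respectively. For
$f,f'\colon V(G)\to\Rp$ we say that $\varphi$ \emph{moves $f$ to $f'$}
if $f'=f+\varphi\fin-\varphi\fout$.

We need two standard facts about flows (see \cite{Schrijver03}). The
first is the max-flow min-cut theorem, applied after joining a new
source to each vertex $v$ with capacity $f(v)$ and each $v$ to a new
sink with capacity $c(v)$.

\begin{theorem}\label{thm:flow}
  Let $f,c\colon V(G)\to\Rp$ and $\lambda\geq0$. If
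  $f(X)\leq c(X)+\lambda\partial(X)$ for all $X\subseteq V(G)$, then
  there is a flow $\varphi\leq\lambda$ which moves $f$ to a function
  $f'$ with $0\leq f'\leq c$.
\end{theorem}

The second is the integrality of minimum cost flows, applied to
$\frac rs\varphi$ in the network in which each vertex $v$ has capacity
$1$ and cost $\rho(v)$.

\begin{theorem}\label{thm:integral}
  Let $A,B\subseteq V(G)$ be disjoint sets of size $s$, let $r\in[s]$
  and let $\rho\colon V(G)\to\Rp$. Suppose that $\varphi$ moves
  $\one_B$ to $\one_A$ and that $\ell:=\varphi\fout+\one_A$ is at most
  $s/r$ at every vertex. Then there is a $B$-$A$ linkage $\RRR$ of
  order $r$ with $\rho(V(\RRR))\leq\frac rs\sum_v\rho(v)\ell(v)$.
\end{theorem}

A \emph{random $x$-$y$ path} is a probability distribution on the
$x$-$y$ paths of a digraph. Its \emph{load} is the function $p$ for
which $p(v)$ is the probability that $v$ lies in the interior of the
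path. The interior meets a set $X$ with probability at most $p(X)$. To
choose disjoint paths we use the local lemma \cite{EL75}, in the form
given in \cite{AS16}.

\begin{theorem}[Lov\'asz Local Lemma]\label{thm:lll}
  Consider finitely many events, each of probability at most $\gamma$
  and each mutually independent of a set of all but at most $D$ of the
  others. If $\mathrm{e}\gamma(D+1)\leq1$, then with positive
  probability none of them occurs.
\end{theorem}

\section{Linked Sets}\label{sec:linked}

The vertices of the subdivided digraph in Theorem~\ref{thm:general} can
be placed arbitrarily in a set which does not depend on that digraph.
The next definition makes this precise.

\begin{definition}[fully linked set]
  A set $Y\subseteq V(G)$ is \emph{fully $m$-linked} if the following
  holds. Let $(x_i,y_i)$, $i\in[q]$, be a sequence of $q\leq m$ pairs
  of vertices of $Y$ with $x_i\neq y_i$, in which vertices and pairs
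  may be repeated. Then $G$ contains $x_i$-$y_i$ paths $P_i$,
  $i\in[q]$, whose interiors are non-empty, pairwise disjoint and
  disjoint from $Y$.
\end{definition}

The following is the result we prove in the rest of the paper.

\begin{theorem}\label{thm:linked}
  Let $m,\kappa,d$ be positive integers with $d\geq10^{47}\kappa^5m$.
  Then every $(d,\kappa)$-balanced digraph contains a fully $m$-linked
  set of size $m$.
\end{theorem}

To deduce Theorem~\ref{thm:general} for a digraph $F$, map $V(F)$
injectively into this set and take one pair for each edge of $F$.

From now on $G$ is a fixed $(d,\kappa)$-balanced digraph.

\section{Getting a Core}\label{sec:core}

In this section we find the part of $G$ in which the fence will be
built. Given a positive integer $s$, define
\[
  g(t):=\min\{t,\;s^{1/3}t^{2/3}\}\qquad(t\geq0).
\]
The function $g$ is non-decreasing, $g(t)/t$ is non-increasing, and
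$g(t)=s^{1/3}t^{2/3}$ for $t\geq s$. The first two properties give
\begin{equation}\label{eq:g}
  \min\{1,j/t\}\leq g(j)/g(t)\qquad\text{for all }j\geq0,\ t>0 .
\end{equation}

\begin{definition}[core]\label{def:core}
  A set $W\subseteq V(G)$ with $|W|\geq2s$ is an \emph{$s$-core} if
  \begin{enumerate}
  \item[(C1)] $\partial(W)\leq\frac d2\,s^{1/3}|W|^{2/3}$, and
  \item[(C2)] $\partial(X)\geq\frac d{12}\,
    g\big(\min\{|W\cap X|,|W\setminus X|\}\big)$ for all
    $X\subseteq V(G)$.
  \end{enumerate}
\end{definition}

Condition (C2) concerns cuts of $G$. The induced digraph $G[W]$ may
well be acyclic.

\begin{theorem}\label{thm:core}
  If $d\geq4s$, then $G$ has an $s$-core.
\end{theorem}

\begin{proof}
  Let $W$ be a smallest non-empty set with
  $\partial(W)\leq\frac d2g(|W|)$. It exists because
  $\partial(V(G))=0$. Let $n:=|W|$. Every set $S$ with
  $1\leq|S|\leq d/2$ satisfies
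  $\partial(S)\geq|S|(d-|S|+1)>\frac d2g(|S|)$. Hence $n>d/2\geq2s$,
  and (C1) holds.

  To prove (C2), let $S$ be a smaller one of $W\cap X$ and
  $W\setminus X$ and let $t:=|S|\leq n/2$. We may assume that $t\geq1$.
  For $x\in[n-t,n]$ we have $x>s$ and $x\geq t$, so
  $g'(x)=\frac23g(x)/x\leq\frac23g(t)/t$. Therefore
  $g(n)-g(n-t)\leq\frac23g(t)$. The number of edges between $S$ and
  $W\setminus S$, in either direction, is
  $\partial(S)+\partial(W\setminus S)-\partial(W)$. By the choice of
  $W$ this is at least
  \[
    \tfrac d2\big(g(t)+g(n-t)-g(n)\big)\geq\tfrac d6\,g(t).
  \]
  Each of these edges leaves or enters $X$. As $G$ is Eulerian, there
  are at most $2\partial(X)$ of them, and (C2) follows.
\end{proof}

\section{From Cores to Spread Fences}\label{sec:fence}

We now show that every core contains a structure which routes many
paths in one direction. We first define this structure and state the
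main theorem of the section.

\begin{definition}[spread pair]
  Let $W\subseteq V(G)$ and $\alpha>0$. A pair $(x,y)$ of vertices of
  $W$ is \emph{$\alpha$-spread} if there is a random $x$-$y$ path in
  $G[W]$ whose load $p$ satisfies $\norm p\leq\alpha$. The pair $(x,x)$
  is $\alpha$-spread, as witnessed by the path of length zero.
\end{definition}

\begin{definition}[spread fence]\label{def:fence}
  An \emph{$(s,\alpha)$-spread fence} in $W$ is a triple $(A,\nu,B)$,
  where $A,B\subseteq W$ are disjoint sets of size $s$ and $\nu$ is a
  probability distribution on $W$, such that
  \begin{enumerate}
  \item[(F1)] $\norm\nu\leq\alpha$,
  \item[(F2)] $\nu(\{y: (a,y)\text{ is not $\alpha$-spread}\})\leq
    \frac1{16}$ for every $a\in A$, and
  \item[(F3)] $\nu(\{y: (y,b)\text{ is not $\alpha$-spread}\})\leq
    \frac1{16}$ for every $b\in B$.
  \end{enumerate}
  We call $A$ the \emph{top} and $B$ the \emph{bottom} of the fence.
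\end{definition}

\begin{theorem}\label{thm:fence}
  Let $0<\alpha\leq s^{-1/3}$ and $d\geq10^{29}\kappa\alpha^{-3}$. Then
  every $s$-core of $G$ contains an $(s,\alpha)$-spread fence.
\end{theorem}

For the rest of this section we fix $s,\alpha$ as in the theorem and an
$s$-core $W$. We set
\[
  n:=|W|,\qquad\eta:=\tfrac1{200},\qquad\eps:=\eta^2\alpha .
\]
As $24\eta^{-12}<10^{29}$, the assumptions imply that
\begin{equation}\label{eq:eps}
  \eps<\tfrac14s^{-1/3},\qquad
  \frac{3\kappa}d\leq\Big(\frac{\eta^2\eps}2\Big)^3
  \qquad\text{and hence}\qquad\eps d^{1/3}\geq1 .
\end{equation}

Let $M$ be the $W\times W$ matrix with $M(x,y)=1/\deg(x)$ if $(x,y)$ is
an edge and $M(x,y)=0$ otherwise. It describes the simple random walk
on $G$, killed when it leaves $W$. For $0\leq z<1$ let
$H_z:=\sum_{i\geq1}z^iM^i$. The row sums of $M$ are at most $1$, so
$H_z$ is finite and continuous in $z$. The next lemma is the only place
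where (C1) is used.

\begin{lemma}\label{lem:tuning}
  There is a $z\in(0,1)$ with
  $\max_{x\in W}\norm{H_z(x,\cdot)}=\eps$.
\end{lemma}

\begin{proof}
  For $i\geq0$ and $y\in W$ let
  $u_i(y):=\sum_{x\in W}\deg(x)M^i(x,y)$. Then $u_{i+1}(y)$ is the sum
  of $u_i(x)/\deg(x)$ over the in-neighbours $x$ of $y$ in $W$. As $y$
  has in-degree $\deg(y)$, induction gives $u_i\leq\deg$ for all $i$.
  The difference $u_i(W)-u_{i+1}(W)$ is the sum of $u_i(x)/\deg(x)$
  over the edges $(x,y)$ leaving $W$, so it is at most $\partial(W)$.

  Let $T:=\lfloor(n/s)^{1/3}\rfloor\geq\frac12(n/s)^{1/3}$. By (C1) we
  have $T\partial(W)\leq dn/2\leq u_0(W)/2$. Thus $u_i(W)\geq u_0(W)/2$
  for all $i\in[T]$. By averaging there is an $x\in W$ with
  \[
    \sum_{y\in W}\sum_{i=1}^TM^i(x,y)\geq\frac T2\geq
    \frac14\Big(\frac ns\Big)^{1/3}.
  \]
  By \eqref{eq:holder}, row $x$ of $\sum_{i=1}^TM^i$ has norm at least
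  $\frac14s^{-1/3}>\eps$. So $\max_x\norm{H_z(x,\cdot)}$ exceeds $\eps$
  when $z$ is close to $1$. It is $0$ when $z=0$, and the lemma follows
  by continuity.
\end{proof}

Fix such a $z$ and put $Q:=zM$ and $H:=H_z$. The \emph{weight} of a
walk in $G[W]$ is the product of the entries of $Q$ along its edges. So
$H(x,y)$ is the total weight of the $x$-$y$ walks of positive length.
Fix a vertex $x_0$ such that $h:=H(x_0,\cdot)$ has norm $\eps$, and
define, on $W$,
\[
  \mu(y):=\Big(\frac{h(y)}\eps\Big)^{3/2},\qquad
  w(y):=\mu(y)^{1/3},\qquad
  \psi(x):=\frac1\eps\sum_{y\in W}H(x,y)\,w(y).
\]
Then $\mu$ is a probability distribution. Also $h(y)w(y)/\eps=\mu(y)$,
so $\psi(x_0)=1$. We think of $\psi(x)$ as measuring how closely the
walk from $x$ resembles the walk from $x_0$. For $0<\theta<1$ let
\[
  U_\theta:=\{x\in W:\psi(x)\geq1-\theta\}.
\]
The next three lemmas show that $\mu$ has no large atoms, that
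$U_\theta$ is not too small, and that each vertex of $U_\theta$ forms a
spread pair with almost every vertex, as measured by $\mu$.

\begin{lemma}\label{lem:atoms}
  For all $y\in W$ we have $w(y)\leq\eta^2\eps/2$ and
  $\mu(y)\leq\eta^2/(4s)$.
\end{lemma}

\begin{proof}
  We have $h(y)=Q(x_0,y)+\sum_uh(u)Q(u,y)$. The entries of $Q$ are at
  most $1/d$, and $y$ has at most $\kappa d$ in-neighbours. By
  \eqref{eq:holder} and \eqref{eq:eps},
  \[
    h(y)\leq\frac{1+\eps(\kappa d)^{1/3}}d\leq2\eps\kappa^{1/3}d^{-2/3}.
  \]
  Hence $\mu(y)\leq3\kappa/d\leq(\eta^2\eps/2)^3$. This gives the first
  bound, and also the second as $\eps^3\leq1/s$.
\end{proof}

\begin{lemma}\label{lem:level}
  For all $0<\theta<1$ we have $\mu(U_\theta)\geq\theta-\eta^2/2$.
\end{lemma}

\begin{proof}
  The number $1=\psi(x_0)$ is a sum over the walks of positive length
  starting at $x_0$, in which a walk ending at $y$ contributes its
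  weight times $w(y)/\eps$. The walks ending in $U_\theta$ contribute
  exactly $\mu(U_\theta)$.

  Cut each of the other walks at its first vertex $v$ outside
  $U_\theta$. Note that $x_0\in U_\theta$. For
  $v\in W\setminus U_\theta$ let $\sigma(v)$ be the total weight of the
  $x_0$-$v$ walks all of whose earlier vertices lie in $U_\theta$. This
  is the probability that the killed Markov chain with transition
  matrix $Q$, started at $x_0$, first visits $W\setminus U_\theta$ at
  $v$. Hence $\sum_v\sigma(v)\leq1$. The rest of the walk is an
  arbitrary walk from $v$, possibly of length zero. By
  Lemma~\ref{lem:atoms}, the other walks therefore contribute at most
  \[
    \sum_{v\in W\setminus U_\theta}\sigma(v)
    \Big(\frac{w(v)}\eps+\psi(v)\Big)\leq\frac{\eta^2}2+1-\theta .
  \]
  Thus $1\leq\mu(U_\theta)+\eta^2/2+1-\theta$, as required.
\end{proof}

\begin{lemma}\label{lem:spread}
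  Let $x\in U_\theta$ and let $Z$ be the set of $y\in W$ such that
  $(x,y)$ is not $\alpha$-spread. Then $\mu(Z)\leq3\theta+3\eta^2$.
\end{lemma}

\begin{proof}
  We claim that every $y\in Z$ satisfies
  \begin{equation}\label{eq:bridge}
    \alpha^{3/2}H(x,y)^{3/2}\leq\sum_{v\in W}H(x,v)^{3/2}H(v,y)^{3/2}.
  \end{equation}
  This is clear if $H(x,y)=0$. Otherwise choose an $x$-$y$ walk of
  positive length with probability proportional to its weight. Cutting
  a walk at an internal occurrence of $v$ gives an $x$-$v$ walk and a
  $v$-$y$ walk, both of positive length, and each such pair of walks
  arises exactly once. So the expected number of internal occurrences
  of $v$ is $H(x,v)H(v,y)/H(x,y)$. By shortening the walk to a path we
  obtain a random $x$-$y$ path whose load at $v$ is at most this
  number. As $y\in Z$, the load has norm greater than $\alpha$. This
  proves \eqref{eq:bridge}.

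  Now sum \eqref{eq:bridge} over $y\in Z$. Every row of $H$ has norm at
  most $\eps$, so
  \[
    \alpha^{3/2}\sum_{y\in Z}H(x,y)^{3/2}\leq
    \sum_vH(x,v)^{3/2}\sum_yH(v,y)^{3/2}\leq\eps^3 .
  \]
  That is, $\norm{H(x,\cdot)\one_Z}\leq\eps^2/\alpha=\eta^2\eps$. We
  apply H\"older's inequality to the sum defining $\psi(x)$, separately
  on $Z$ and on $W\setminus Z$. Since $w^3=\mu$, this gives
  \[
    1-\theta\leq\psi(x)\leq\eta^2\mu(Z)^{1/3}+\big(1-\mu(Z)\big)^{1/3}
    \leq\eta^2+1-\tfrac13\mu(Z).\qedhere
  \]
\end{proof}

We can now construct the fence.

\begin{proof}[Proof of Theorem~\ref{thm:fence}]
  By Lemma~\ref{lem:level} we have $\mu(U_\eta)\geq\eta/2$. Let $\nu$
  be $\mu$ conditioned on $U_\eta$, so that $\nu\leq2\mu/\eta$. As
  $\nu$ is a probability distribution, Lemma~\ref{lem:atoms} gives
  \[
    \norm\nu\leq\big(\max_y\nu(y)\big)^{1/3}\leq
    (2/\eta)^{1/3}\,\eta^2\eps/2\leq\alpha .
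  \]
  This is (F1).

  Next, $\mu(U_{\eta^2})\geq\eta^2/2$ by Lemma~\ref{lem:level}, so
  $|U_{\eta^2}|\geq2s$ by Lemma~\ref{lem:atoms}. Choose
  $A\subseteq U_{\eta^2}$ of size $s$. For $a\in A$, the set in (F2)
  has $\mu$-measure at most $6\eta^2$ by Lemma~\ref{lem:spread}. Its
  $\nu$-measure is therefore at most $12\eta\leq\frac1{16}$.

  Finally, choose $y$ according to $\nu$ and, independently, $b$
  according to $\mu$. As $y\in U_\eta$, Lemma~\ref{lem:spread} shows
  that $(y,b)$ fails to be $\alpha$-spread with probability at most
  $3\eta+3\eta^2\leq\frac1{32}$. By Markov's inequality, the vertices
  $b$ which satisfy the inequality in (F3) have $\mu$-measure at least
  $\frac12$. By Lemma~\ref{lem:atoms} there are at least $2s$ of them.
  Let $B$ consist of $s$ such vertices outside $A$.
\end{proof}

\section{From Spread Fences to Subdivisions}\label{sec:closing}

So far we have a core and a spread fence inside it. It remains to get
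from the bottom of the fence back to its top without destroying the
fence. The main result of this section is the following.

\begin{theorem}\label{thm:closing}
  Let $m\geq1$, $s:=216\kappa m$ and
  $\alpha:=10^{-5}\kappa^{-1}s^{-1/3}$. If an $s$-core of $G$ contains
  an $(s,\alpha)$-spread fence, then $G$ contains a fully $m$-linked
  set of size $m$.
\end{theorem}

We first find a bottom-up linkage of small weight, then show how to
choose disjoint paths for spread pairs, and finally combine the two.

\subsection{Light bottom-up linkages}

The aim of this subsection is the next lemma. Its linkage may leave the
core, and we have no bound on the length of its paths.

\begin{lemma}\label{lem:light}
  Let $r$ be a positive integer, let $s=72\kappa r$ and let $W$ be an
  $s$-core. Let $A,B\subseteq W$ be disjoint sets of size $s$ and let
  $\rho\colon W\to\Rp$. Then $G$ contains a $B$-$A$ linkage $\RRR$ of
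  order $r$ with $\rho(V(\RRR))\leq3s^{1/3}\norm\rho$.
\end{lemma}

We spread out the mass on $B$ in stages, halving its maximum at each
stage. We do the same backwards from $A$ and then join the two results.
For $t\geq s$, call a function $f\colon W\to\Rp$ \emph{$t$-flat} if
$f(W)=s$ and $f\leq s/t$, and let
\[
  \lambda(t):=\frac{12s}{d\,g(t)} .
\]

\begin{lemma}\label{lem:transport}
  Let $W$ be an $s$-core, let $t\geq s$ and let $f$ be $t$-flat.
  \begin{enumerate}
  \item For every $t$-flat $f'$ there is a flow
    $\varphi\leq\lambda(t)$ moving $f$ to $f'$.
  \item If $4t\leq|W|$, then there is a flow $\varphi\leq\lambda(t)$
    moving $f$ to some $2t$-flat function, such that
    $\varphi\fout(v)>0$ for at most $2t$ vertices $v\in W$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $X\subseteq V(G)$ and $j:=\min\{|W\cap X|,|W\setminus X|\}$. By
  \eqref{eq:g} and (C2),
  \begin{equation}\label{eq:cut}
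    \min\{s,js/t\}\leq s\,g(j)/g(t)\leq\lambda(t)\,\partial(X).
  \end{equation}

  For Part (1), note that
  \[
    f(X)-f'(X)\leq\min\{f(X),f'(W\setminus X)\}\leq\min\{s,js/t\}.
  \]
  By \eqref{eq:cut}, Theorem~\ref{thm:flow} applies with $c:=f'$. The
  resulting function is at most $f'$ and has the same sum, so it equals
  $f'$.

  For Part (2), let $c:=\frac s{2t}\one_W$. If $|W\cap X|\geq2t$, then
  $c(X)\geq s\geq f(X)$. Otherwise $j=|W\cap X|$, and
  $f(X)\leq\lambda(t)\partial(X)$ by \eqref{eq:cut}. So
  Theorem~\ref{thm:flow} gives a flow $\varphi\leq\lambda(t)$ moving
  $f$ to a $2t$-flat function $f'$. The set of all such flows is
  compact, and we choose one for which $\sum_e\varphi(e)$ is minimum.
  Then the edges with positive flow contain no cycle.

  Let $v\in W$ with $\varphi\fout(v)>0$. Take a maximal path from $v$
  along edges with positive flow. It ends in a vertex $u\neq v$ with
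  $\varphi\fin(u)>0=\varphi\fout(u)$, so $f'(u)>0$. Decreasing
  $\varphi$ slightly along this path decreases $f'(u)$, increases
  $f'(v)$ and changes no other value of $f'$. By minimality we must
  therefore have $f'(v)=s/(2t)$. As $f'(W)=s$, there are at most $2t$
  such vertices $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
  Let $t_j:=2^js$ and let $J\geq0$ be least such that $4t_J>|W|$. The
  function $f_0:=\one_B$ is $t_0$-flat. For $0\leq j<J$,
  Lemma~\ref{lem:transport}(2) gives a $t_{j+1}$-flat function
  $f_{j+1}$ and a flow $\varphi_j\leq\lambda(t_j)$ moving $f_j$ to
  $f_{j+1}$, such that $\varphi_j\fout$ is non-zero on at most $2t_j$
  vertices of $W$.

  Reversing all edges of $G$ does not change $\partial$, so $W$ is also
  an $s$-core of the reversed digraph. We apply the same construction
  there, starting with $\tilde f_0:=\one_A$. For $0\leq j<J$ this gives
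  a $t_{j+1}$-flat function $\tilde f_{j+1}$ and a flow
  $\tilde\varphi_j\leq\lambda(t_j)$ in $G$ moving $\tilde f_{j+1}$ to
  $\tilde f_j$, such that $\tilde\varphi_j\fin$ is non-zero on at most
  $2t_j$ vertices of $W$. Finally, Lemma~\ref{lem:transport}(1) gives a
  flow $\varphi_J\leq\lambda(t_J)$ moving $f_J$ to $\tilde f_J$.

  The sum $\varphi$ of all these flows moves $\one_B$ to $\one_A$.
  Adding up the equations
  $\tilde f_j+\tilde\varphi_j\fout=\tilde f_{j+1}+\tilde\varphi_j\fin$
  for $j<J$, we see that
  \[
    \ell:=\varphi\fout+\one_A=
    \sum_{j<J}\big(\varphi_j\fout+\tilde\varphi_j\fin\big)
    +\big(\varphi_J\fout+\tilde f_J\big).
  \]
  For each $0\leq j\leq J$ there are two functions with index $j$ on
  the right. Each of them is at most
  $\kappa d\,\lambda(t_j)=12\kappa\,2^{-2j/3}$ at every vertex of $G$;
  for $\tilde f_J$ this holds because $\tilde f_J\leq2^{-J}$. Each of
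  them is non-zero on at most $4t_j$ vertices of $W$. Hence
  \[
    \ell\leq24\kappa\sum_{j\geq0}2^{-2j/3}\leq72\kappa=s/r .
  \]
  As $\rho$ vanishes outside $W$, \eqref{eq:holder} gives
  \[
    \sum_v\rho(v)\ell(v)\leq
    24\kappa\sum_{j\geq0}2^{-2j/3}(4\cdot2^js)^{1/3}\norm\rho
    \leq216\kappa\,s^{1/3}\norm\rho ,
  \]
  where we used $4^{1/3}/(1-2^{-1/3})<9$. The lemma now follows from
  Theorem~\ref{thm:integral}.
\end{proof}

\begin{remark}
  This explains the choice of exponents. If cuts of the core grow like
  $t^a$ and loads are measured in $\ell^p$, then Lemma~\ref{lem:tuning}
  needs $ap\leq1$, while the last series above converges only if
  $a>1-1/p$. No $a$ satisfies both conditions when $p=2$, but $a=2/3$
  does when $p=3/2$.
\end{remark}

\subsection{Choosing disjoint paths}

A spread path can be conditioned to avoid the vertices on which its
load is large. After this, two such paths rarely meet.

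\begin{lemma}\label{lem:disjoint}
  Let $Z\subseteq V(G)$, $\alpha>0$ and $400q\alpha^3\leq1$. Suppose
  that for each $i\in[q]$ there is a random $x_i$-$y_i$ path whose load
  $p_i$ satisfies $\norm{p_i}\leq\alpha$ and $p_i(Z)\leq\frac12$. Then
  there are $x_i$-$y_i$ paths, $i\in[q]$, whose interiors are pairwise
  disjoint and disjoint from $Z$.
\end{lemma}

\begin{proof}
  Let $Z_i:=\{v:p_i(v)^{1/2}>4\alpha^{3/2}\}$. Since
  $\sum_vp_i(v)^{3/2}\leq\alpha^{3/2}$, we have $p_i(Z_i)\leq\frac14$.
  So the interior of the $i$-th random path avoids $Z\cup Z_i$ with
  probability at least $\frac14$. Condition on this event. The new load
  $p_i'$ is at most $4p_i$ and vanishes on $Z_i$. Therefore
  \[
    \sum_vp_i'(v)^2\leq16\cdot4\alpha^{3/2}\sum_vp_i(v)^{3/2}
    \leq64\alpha^3 .
  \]

  Sample the $q$ conditioned paths independently. For $i\neq j$, the
  interiors of the $i$-th and the $j$-th path meet with probability at
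  most $\sum_vp_i'(v)p_j'(v)$, which is at most $64\alpha^3$ by the
  Cauchy--Schwarz inequality. This event is mutually independent of the
  corresponding events for all pairs disjoint from $\{i,j\}$, and there
  are only $2(q-2)$ other pairs. As
  $\mathrm{e}\cdot64\alpha^3\cdot2q\leq400q\alpha^3\leq1$,
  Theorem~\ref{thm:lll} gives the required paths.
\end{proof}

\subsection{Constructing the linked set}

We have no control over which vertex of the bottom is linked to which
vertex of the top. We therefore fix the linkage first and choose the
linked set afterwards, from the middle of the fence.

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
  Let $(A,\nu,B)$ be an $(s,\alpha)$-spread fence in an $s$-core $W$.
  Let $r:=3m$ and $\beta:=\alpha s^{1/3}=10^{-5}/\kappa$. Note that
  $s=72\kappa r$.

  \smallskip\noindent\textit{Step 1. The bottom-up linkage. }
  For each $\alpha$-spread pair $(x,y)$ fix a random $x$-$y$ path in
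  $G[W]$ whose load $p_{x,y}$ has norm at most $\alpha$. For all other
  pairs let $p_{x,y}:=0$. Define $\rho\colon W\to\Rp$ by
  \[
    \rho:=\nu+\frac1s\sum_{a\in A}\sum_{y\in W}\nu(y)\,p_{a,y}
    +\frac1s\sum_{b\in B}\sum_{y\in W}\nu(y)\,p_{y,b}.
  \]
  By (F1) and the triangle inequality, $\norm\rho\leq3\alpha$. By
  Lemma~\ref{lem:light} there is a $B$-$A$ linkage
  $\RRR=\{R_1,\dots,R_r\}$ whose vertex set $L:=V(\RRR)$ satisfies
  $\rho(L)\leq9\beta$. Let $b_j\in B$ be the first and $a_j\in A$ the
  last vertex of $R_j$.

  \smallskip\noindent\textit{Step 2. The linked set. }
  Call a pair $(x,y)$ \emph{usable} if it is $\alpha$-spread and
  $p_{x,y}(L)\leq\frac14$. Say that $j\in[r]$ \emph{serves} $y\in W$ if
  both $(a_j,y)$ and $(y,b_j)$ are usable. Let $N(y)$ be the number of
  indices which do not serve $y$. The vertices $a_j$ are distinct, and
  so are the vertices $b_j$. Hence (F2) and (F3) give
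  \begin{align*}
    \sum_y\nu(y)N(y)&\leq\frac r{16}+\frac r{16}
    +4\sum_{j=1}^r\sum_y\nu(y)\big(p_{a_j,y}(L)+p_{y,b_j}(L)\big)\\
    &\leq\frac r8+4s\,\rho(L)
    \leq\Big(\frac18+36\cdot72\cdot10^{-5}\Big)r\leq\frac r6 .
  \end{align*}
  By Markov's inequality, the vertices with $N(y)>r/3$ have
  $\nu$-measure at most $\frac12$. Also
  $\nu(L)\leq\rho(L)\leq\frac14$. So the set
  \[
    Y_0:=\{y\in W\setminus L:N(y)\leq r/3\}
  \]
  has $\nu(Y_0)\geq\frac14$. By \eqref{eq:holder} and (F1), a set of at
  most $s$ vertices has $\nu$-measure at most $\beta<\frac14$. Hence
  $|Y_0|>s\geq m$. Choose $Y\subseteq Y_0$ of size $m$.

  \smallskip\noindent\textit{Step 3. Routing. }
  We show that $Y$ is fully $m$-linked. Let $(x_i,y_i)$, $i\in[q]$, be
  pairs of distinct vertices of $Y$, where $q\leq m$. For each $i$, at
  least $r/3=m$ indices serve both $x_i$ and $y_i$. So we can greedily
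  choose distinct indices $j(1),\dots,j(q)$ such that $j(i)$ serves
  $x_i$ and $y_i$.

  The $2q$ pairs $(x_i,b_{j(i)})$ and $(a_{j(i)},y_i)$ are usable. Let
  $Z:=L\cup Y$. By \eqref{eq:holder}, the load $p$ of each of these
  pairs satisfies $p(Z)\leq\frac14+\alpha m^{1/3}\leq\frac12$. Moreover
  $400\cdot2q\,\alpha^3\leq400\beta^3\leq1$. By
  Lemma~\ref{lem:disjoint} there are paths $S_i$ from $x_i$ to
  $b_{j(i)}$ and $S_i'$ from $a_{j(i)}$ to $y_i$, for $i\in[q]$, whose
  interiors are pairwise disjoint and avoid $L\cup Y$.

  Let $P_i$ be the concatenation of $S_i$, $R_{j(i)}$ and $S_i'$. The
  paths $R_{j(i)}$ are pairwise disjoint and avoid $Y$. So each $P_i$
  is an $x_i$-$y_i$ path, and the interiors of $P_1,\dots,P_q$ are
  non-empty, pairwise disjoint and disjoint from $Y$.
\end{proof}

It remains to put the three main steps together.

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
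  Let $s$ and $\alpha$ be as in Theorem~\ref{thm:closing}. Then
  $d\geq4s$, $\alpha\leq s^{-1/3}$ and
  \[
    10^{29}\kappa\alpha^{-3}=216\cdot10^{44}\kappa^5m\leq d .
  \]
  By Theorem~\ref{thm:core}, $G$ has an $s$-core. By
  Theorem~\ref{thm:fence}, this core contains an $(s,\alpha)$-spread
  fence. By Theorem~\ref{thm:closing}, $G$ has a fully $m$-linked set
  of size $m$.
\end{proof}

As explained in Section~\ref{sec:linked}, this proves
Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}.

\section{Conclusion}

We have shown that the degree which forces a subdivision of the
complete digraph on $k$ vertices in a regular digraph is $\Theta(k^2)$.
The proof gives more. Although a $d$-regular digraph need not have a
highly connected subdigraph, it has a set of $\Omega(d)$ vertices
between which any $\Omega(d)$ connections can be routed disjointly. This
set can serve as a substitute for the highly linked subgraphs used in
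undirected embedding problems.

We have not answered the question of Aboulker et al.\
\cite{Aboulker19} for general highly connected digraphs. Connectivity
provides a bottom-up linkage for any fence, but it does not by itself
provide a light one. For that we needed condition (C2), which was
derived from the Eulerian property. We also do not know whether this
property can be dropped from Theorem~\ref{thm:general}.

\begin{problem}
  Is there, for all $k$ and $\kappa$, an integer $d$ such that every
  digraph with minimum out-degree at least $d$ and maximum in-degree at
  most $\kappa d$ contains a subdivision of the complete digraph on $k$
  vertices?
\end{problem}

\end{document}
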